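\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Qtr}{\QQ^{\mathrm{tr}}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\bS}{\mathbf S}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{\widehat{vol}}
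\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\Spec}{Spec}

\title{Globally valued fields: totally real points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the field of totally real algebraic numbers is existentially closed among the globally valued fields whose Archimedean places are real. So on a variety of any dimension, the product formula is the only constraint on the heights and the distribution of generic totally real points. This adds optimal heights to the local-global principle of Moret-Bailly and Pop. It shows that Smyth's method of auxiliary functions is optimal in every dimension, and it extends Smith's solution of a problem of Serre to several variables, up to negligible denominators.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $x\in\ov\QQ^n$ have integral coordinates, and let $f\in\ZZ[z_1,\dots,z_n]$ be non-zero at $x$. By the product formula, the mean of $\log|f|$ over the conjugates of $x$ is non-negative. Call a sequence of points \emph{generic} if every proper subvariety contains only finitely many of its terms. If the Galois orbits of a generic sequence of integral points stay bounded and converge to a measure $\mu$, it follows that
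\begin{equation}\label{eq:smyth}
\int\log|f|\,d\mu\geqslant0\quad\text{for all non-zero }f\in\ZZ[z_1,\dots,z_n].
\end{equation}
For totally real algebraic integers, these inequalities underlie Smyth's method \cite{Smy}, and Serre \cite{Ser} asked which measures occur as limits. Smith \cite{Smi} proved that for $n=1$ the inequalities \eqref{eq:smyth} are the only constraint. See \cite{OS} for a complex version.

Globally valued fields (GVFs), whose foundations are laid in \cite{BDHS}, give such questions a general form. A GVF structure on the function field of a variety $X$ assigns heights to the generic point of $X$, consistently with the product formula. Szachniewicz \cite{Sza} proved that over $\QQ$ every such assignment is a limit of algebraic points. In other words, $\ov\QQ$ is existentially closed. The function field case is due to Ben Yaacov and Hrushovski \cite{BH}. GVFs have since become a tool for uniform height bounds \cite{Hul,LLY}.

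Szachniewicz's theorem does not reach totally real points. If the given Archimedean places are real, it yields points most of whose conjugates are close to $X(\RR)$, and a Galois orbit cannot simply be perturbed. On the other hand, the local-global principle of Moret-Bailly \cite{MB} and Pop \cite{Pop} yields totally real points, with no control of their heights. On curves, capacity theory gives both kinds of control \cite{Rob,Rum,Smi}, by constructing one function with only real zeros. In dimension $n$ one would need $n$ sections with only real common zeros, and for $n\geqslant3$ there are more zeros than parameters. In this paper we obtain both kinds of control in every dimension.

\begin{definition}
A GVF $F$ with $\height(2)=\log2$ is \emph{totally real} if for all $x\in F$ we have $1+x^2\neq0$ and
\[\int\min\bigl(v(2)^-,\,v(1+x^2)^+\bigr)\,dv=0,\qquad\text{where }a^{\pm}=\max(\pm a,0).\]
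\end{definition}

These are universal axioms. If $F$ is countable, it is represented by an adelic curve \cite[Corollary 1.3]{BDHS}, and the axioms say that almost every Archimedean completion of $F$ is $\RR$. Indeed, a dense subfield of $\CC$ contains an $x$ with $|1+x^2|<1$. The basic example is the field $\Qtr$ of totally real algebraic numbers, with the Weil height.

\begin{theorem}\label{thm:ec}
The field $\Qtr$ is existentially closed in each of its totally real GVF extensions. Every totally real GVF embeds in an ultrapower of $\Qtr$.
\end{theorem}

We prove this in a more precise geometric form. A GVF structure on the function field of an arithmetic variety $\cX$ is a functional $\tau$ on hermitian line bundles. Its Archimedean places define a probability measure $\mu_\tau$ on the complex points of the generic fibre $X$; see Section \ref{sec:weights}.

\begin{theorem}\label{thm:main}
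Let $\tau$ be a totally real GVF structure on the function field of an arithmetic variety $\cX$. Let $U$ be an open subset of $X(\RR)$ containing the support of $\mu_\tau$. Then there is a generic sequence of points $x_j\in X(\Qtr)$, all of whose conjugates lie in $U$, such that
\[h_{\ov E}(x_j)\longrightarrow\tau(\ov E)\]
for every hermitian line bundle $\ov E$ on every birational model of $\cX$.
\end{theorem}

Conversely, any such limit of totally real points is a totally real GVF structure. So the theorem describes all possible limits. Here are two consequences that do not mention GVFs. The first says that a lower bound for the heights of generic totally real points can always be proved, up to an arbitrarily small error, by one auxiliary section.

\begin{corollary}\label{cor:duality}
Let $\cX$ be a normal arithmetic variety such that every component of $X(\CC)$ has a real point. Let $\ov L=(\cL,\varphi)$ be a hermitian line bundle with $L$ big on $X$. Then the infimum of $\liminf_jh_{\ov L}(x_j)$ over all generic sequences in $X(\Qtr)$ equals
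\[\sup\Bigl\{-\frac1M\log\sup_{X(\RR)}|s|e^{-M\varphi}\ :\ M\geqslant1,\ 0\neq s\in H^0(\cX,M\cL)\Bigr\}.\]
\end{corollary}

Without the reality condition, this is the formula for the essential minimum of Balla\"y \cite{Bal} and Qu--Yin \cite{QY}. For the second consequence, let $\mathrm{den}(x)$ be the contribution of the finite places to the Weil height $h(1:x)$.

\begin{corollary}\label{cor:serre}
Let $\mu$ be a probability measure with compact support in a bounded open set $U\subset\RR^n$. The following are equivalent:
\begin{enumerate}
\item $\mu$ satisfies \eqref{eq:smyth};
\item there is a generic sequence $x_j\in(\Qtr)^n$, with all conjugates in $U$, whose Galois orbits converge to $\mu$ and such that $\mathrm{den}(x_j)\to0$.
\end{enumerate}
\end{corollary}

For $n=1$, Smith obtains $\mathrm{den}(x_j)=0$. We do not prove exact integrality in higher dimension, and we do not treat totally $p$-adic points.

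The proof has four steps.
\begin{itemize}
\item We approximate $\tau$ by $\ov E\mapsto\ov A^n\cdot\ov E/A^n$, where $\ov A$ is nef and its Monge--Amp\`ere measure lies on $X(\RR)$. This adapts the volume maximisation of \cite{BH,Sza} (Section \ref{sec:pol}).
\item We cut $X$ down to a curve $C$, by sections with totally real coefficients that stay close to prescribed real ones (Section \ref{sec:boxes}). Rounding to a lattice is used in the same spirit in \cite{Smi}.
\item We sweep the curvature of $\ov A|_C$ onto $C(\RR)$ (Sections \ref{sec:necks} and \ref{sec:energy}).
\item We find the points on $C$, following the ideas of Robinson \cite{Rob} and Rumely \cite{Rum} (Section \ref{sec:curves}).
\end{itemize}
The main difficulty is the third step. The curve has very large degree, and the sweeping changes heights by an amount governed by the Green function of $C(\CC)\setminus C(\RR)$, which is not small in general. We take $C$ exponentially close to a union of many curves, a small fraction of which are real linear sections of $X$. Perturbing a nodal curve is a classical device of real algebraic geometry. Here its purpose is that mass can cross the necks that replace the nodes at almost no cost, and so reach the real linear sections.

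\section{Weights}\label{sec:weights}

In this section we fix notation and state the results that we quote.

An \emph{arithmetic variety} $\cX$ is an integral scheme, projective and flat over $\ZZ$, with smooth generic fibre $X$. We put $n=\dim X$. The manifold $X(\CC)$ has one component for each embedding of the field of constants of $X$. A \emph{model} is an arithmetic variety with a birational morphism to $\cX$.

We write metrics additively. A \emph{weight} $\varphi$ on a line bundle is a continuous metric, invariant under conjugation. A section $s$ has length $|s|e^{-\varphi}$, and $\|s\|_\varphi$ is the supremum of its length. We normalise $dd^c$ so that $dd^c\log|s|$ is the zero current of $s$, and call $\varphi$ \emph{psh} if $dd^c\varphi\geqslant0$. A section is \emph{real} if it commutes with conjugation. Heights are absolute, so adding a function to $\varphi$ adds its mean over the conjugates of $x$ to $h_{\ov L}(x)$.

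A hermitian line bundle $\ov L=(\cL,\varphi)$ is \emph{nef} if $\cL$ is relatively nef, $\varphi$ is psh and all heights are non-negative. It is \emph{ample} if $\cL$ is ample, $\varphi$ is smooth and psh, and $H^0(\cX,M\cL)$ is generated by sections of norm less than $1$ for large $M$. We say that $\ov L$ has \emph{small bases} if $H^0(\cX,M\cL)$ has a $\ZZ$-basis of sections of norm at most $e^{o(M)}$. Ample bundles have small bases.

By \cite[Theorem C]{Sza} and \cite[Theorem 8.1]{BDHS}, a GVF structure on $\QQ(X)$ with $\height(2)=\log2$ amounts to a $\QQ$-linear functional $\tau$ on the hermitian $\QQ$-line bundles on models, which is non-negative on effective classes and satisfies $\tau(\ov1)=1$. Here $\ov1$ is the trivial bundle with the constant weight $1$. The height of a tuple of rational functions is the value of $\tau$ on the corresponding pullback of $\cO(1)$, with the maximum weight.

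On the weights of the trivial bundle, $\tau$ is integration against a probability measure $\mu_\tau$. This is the distribution of the Archimedean places of $\QQ(X)$, regarded as complex points. So $\tau$ is totally real if and only if, on every model, $\mu_\tau$ is carried by the real points. Every component of $X(\CC)$ has positive mass, because a number field has only one GVF structure with $\height(2)=\log 2$ \cite[Lemma 10.2]{BDHS}.

We use the following results. The first two extend from smooth to continuous weights by uniform approximation.
\begin{itemize}
\item[(A)] \cite{Yua08} If $\ov A,\ov B$ are nef, then $\vol(\ov A)=\ov A^{n+1}$ and $\vol(\ov A-\ov B)\geqslant\ov A^{n+1}-(n+1)\ov A^n\cdot\ov B$.
\item[(B)] \cite{Che,Yua09} If $\ov D$ is big and $\eta>0$, then some model carries an ample $\QQ$-bundle $\ov A$ with $\ov D-\ov A$ effective and $\ov A^{n+1}>\vol(\ov D)-\eta$.
\item[(C)] \cite{Yua08,CLT} Let $\pi$ be a finite map from a curve over a number field to $\PP^1$. Let $x_j$ be distinct points with $\pi(x_j)\in2\cos(2\pi\QQ)$. Then $h_{\ov E}(x_j)$ converges to a limit that depends only on the map and on $\ov E$. This is equidistribution for the pullback of the canonical height of $z^2-2$.
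\item[(D)] \cite{BT,BB,BBW} Let $w$ be a smooth weight on an ample bundle. Let $\Omega$ be $X(\RR)$, or a finite union of closed coordinate balls of $X(\RR)$, and assume that $\Omega$ meets every component of $X(\CC)$. The \emph{envelope} $u$ of $w$ over $\Omega$ is the supremum of the psh weights that are at most $w$ on $\Omega$. It is continuous and psh, and $(dd^cu)^n$ is carried by the \emph{contact set} $\{z\in\Omega:u(z)=w(z)\}$.
\item[(E)] \cite{Dem,BT,BBW} A psh weight $\varphi$ on an ample bundle $L$ is a uniform limit of smooth weights with positive curvature. If $(e_\alpha)$ is an orthonormal basis of real sections of $ML$, for the $L^2$ product given by $\varphi$ and a volume form, then $\max_\alpha|e_\alpha|=e^{M\varphi+o(M)}$ uniformly. Products of curvature currents are weakly continuous under uniform limits of psh weights.
\end{itemize}

\section{Polarisations}\label{sec:pol}

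In this section we approximate a totally real GVF structure by one that comes from an envelope.

\begin{proposition}\label{prop:pol}
Let $\tau$ and $U$ be as in Theorem \ref{thm:main}. Fix finitely many nef bundles $\ov E$ on $\cX$, and $\eta>0$. Then on some model there are an ample line bundle $\cA$ and a smooth weight $w$ with the following properties. If $u$ is the envelope of $w$ over the real points and $\ov A=(\cA,u)$, then $\ov A$ is nef and has small bases, the contact set lies over $U$, and
\[\bigl|\ov A^n\cdot\ov E/A^n-\tau(\ov E)\bigr|<\eta\quad\text{for each }\ov E.\]
\end{proposition}

\begin{proof}
Choose a finite union $\Omega_0\subset U$ of closed balls meeting every component of $X(\CC)$. Take an ample hermitian bundle and replace its weight by the envelope over $\Omega_0$. The result $\ov H$ is nef and big. The functional $\tau_0(\ov D)=\ov H^n\cdot\ov D/H^n$ is a totally real GVF structure, with measure on $\Omega_0$. Replace $\tau$ by $(1-\eta')\tau+\eta'\tau_0$, for a small $\eta'>0$. Then $\tau\geqslant\eta'\tau_0$ on nef classes.

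Let $V$ be the supremum of $\ov A^{n+1}$ over all nef $\QQ$-bundles $\ov A$ on models with $\tau(\ov A)\leqslant1$. For these $\ov A$, the number $\ov H^n\cdot\ov A$ is bounded. By (A), there is a fixed $c>0$ such that $\ov H-c\ov A$ is big, so $c^{n+1}\ov A^{n+1}\leqslant\ov H^{n+1}$. Hence $0<V<\infty$. By (B),
\[\vol(\ov D)\leqslant V\tau(\ov D)^{n+1}\quad\text{for all big }\ov D.\]

Suppose that $\ov A$ is nef, $\tau(\ov A)\leqslant1$ and $\ov A^{n+1}\geqslant V-s^2$, where $s>0$ is small and rational. Apply the last inequality to $\ov A\pm s\ov E$, using (A). This gives
\[V-s^2\pm(n+1)s\,\ov A^n\cdot\ov E\leqslant V\bigl(1\pm s\tau(\ov E)\bigr)^{n+1},\]
which is trivial if $\ov A-s\ov E$ is not big. So $\ov A^n\cdot\ov E=V\tau(\ov E)+O(s)$, with a constant independent of $\ov A$. For $\ov E=\ov1$ this reads $A^n=V+O(s)$. So every such $\ov A$ satisfies the required estimate, if $s$ is small.

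By (B) there is such an $\ov A_0=(\cA,\varphi_0)$ that is ample. Choose a smooth invariant function $\chi\geqslant0$ on $X(\CC)$ that vanishes on the support of $\mu_\tau$ and on $\Omega_0$, and equals $1$ on $X(\RR)\setminus U$. Put $w=\varphi_0+p\chi$, and let $u$ be its envelope over the real points of the model.

We have $u\geqslant\varphi_0$, with equality on the support of $\mu_\tau$. So $\ov A=(\cA,u)$ is nef, has small bases, and satisfies $\tau(\ov A)=\tau(\ov A_0)$ and $\ov A^{n+1}\geqslant\ov A_0^{n+1}$. Moreover $u\leqslant\varphi_0$ over $\Omega_0$, so $u-\varphi_0$ is bounded independently of $p$, by (D). For large $p$ the contact set therefore lies over $U$. Finally, replace $\ov A$ by a multiple to make $\cA$ a line bundle.
\end{proof}

\section{Boxes}\label{sec:boxes}

In this section we approximate real sections by sections over $\Qtr$, while controlling the height of their zero locus. For an odd prime $\ell$ put $t_\ell=2\cos(2\pi/\ell)$. We say that a property holds for \emph{nested} primes if it holds when $\ell_1$ is large, $\ell_2$ is large in terms of $\ell_1$, and so on.

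\begin{lemma}\label{lem:avoid}
Let $\cO$ be the ring of integers of a number field, and let $B\subset\mathbb A^N_{\cO}$ be closed of codimension at least $2$. For nested primes, the integral point $(t_{\ell_1},\dots,t_{\ell_N})$ does not meet $B$, and its generic point avoids any given hypersurface.
\end{lemma}

\begin{proof}
Project to the first coordinate. The points of $\mathbb A^1_{\cO}$ whose whole fibre lies in $B$ form a finite set of closed points. If $t_\ell$ reduces to one of them, then a primitive $\ell$-th root of unity reduces to a root of one of finitely many quadratic polynomials over finite fields. This bounds $\ell$. Also, in characteristic zero, only finitely many fibres of $B$ have codimension less than $2$. So for large $\ell$, the slice of $B$ at $t_\ell$ has codimension at least $2$ in $\mathbb A^{N-1}$ over the integers of the enlarged field. Now use induction. The second assertion is clear.
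\end{proof}

\begin{proposition}\label{prop:box}
Let $\cY$ be an arithmetic variety with $d=\dim Y$, and let $\ov L=(\cL,\varphi)$ have small bases, with $\cL$ ample and $\varphi$ psh. Fix finitely many nef bundles $\ov E$ with smooth weights, a proper closed subset $Y_0\subset Y$, an integer $1\leqslant c\leqslant d$ and $\theta>0$. Let $M$ be large, and let $F=(F_1,\dots,F_c)$ be real sections of $ML$ with $\|F_i\|_{M\varphi}\leqslant e^{\theta M}$. Call a tuple of real sections \emph{near $F$} if it is within $e^{-\theta M}$ of $F$. Assume that every tuple near $F$ is transversal.

Then there are a totally real number field $K$, linearly disjoint from the constants of $Y$, and a tuple $F'$ over $K$, such that:
\begin{enumerate}
\item every conjugate of $F'$, divided by $e^{2\theta M}$, is near $F$;
\item the zero locus $Z$ of $F'$ is not contained in $Y_0$;
\item for each $\ov E$, with a constant depending only on $d$ and $L^{d-1}\cdot E$,
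\[\frac{\ov L^{d-c}\cdot\ov E\cdot Z}{[K:\QQ]\,M^c}=\ov L^d\cdot\ov E+O(\theta).\]
\end{enumerate}
If $c=d=1$, we can also arrange that $Z$ has a closed point $x\notin Y_0$ with $h_{\ov E}(x)=\ov L\cdot\ov E/\deg L+O(\theta)$ for each $\ov E$.
\end{proposition}

\begin{proof}
Let $s_1,\dots,s_N\in H^0(\cY,M\cL)$ consist of a small basis, together with lattice approximations to the sections $e^{\theta M/4}e_\alpha$ from (E). Repeat the last one, so that $s_N=s_{N-1}$. Then $N=e^{o(M)}$, all norms are at most $e^{\theta M/2}$, and at each point some $s_\alpha$ has length at least $1$. Let $g_i$ be a lattice point within $e^{o(M)}$ of $e^{2\theta M}F_i$, and put
\[F_i'=g_i+\sum_\alpha t_{i\alpha}s_\alpha.\]
For all $t_{i\alpha}\in[-2,2]$, the tuple $e^{-2\theta M}F'$ is near $F$. We take $t_{i\alpha}=t_{\ell_{i\alpha}}$ for nested primes, in lexicographic order. This gives (1), and Lemma \ref{lem:avoid} gives (2).

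The $s_\alpha$ embed every fibre of $\cY\to\Spec\ZZ$. Vanishing on a subvariety of positive dimension is therefore at least two linear conditions. So the parameters for which the zero locus in a fibre has excess dimension form a closed set of codimension at least $2$ in $\mathbb A^{cN}_\ZZ$. By Lemma \ref{lem:avoid}, the intersection of the divisors of the $F'_i$ is proper and has no vertical component.

To prove (3), replace $\varphi$ by a smooth psh weight between $\varphi$ and $\varphi+\theta$. This changes both sides by $O(\theta)$. By the induction formula for heights, the difference of the two sides is then the mean, over the conjugates of $F'$, of
\[\sum_{i=1}^cM^{-i}\int_{F_1'=\dots=F_{i-1}'=0}\log\bigl(|F_i'|e^{-M\varphi}\bigr)\,(dd^c\varphi)^{d-i}\wedge c_1(\ov E).\]
The $i$-th integral is taken against a positive measure of mass $M^{i-1}L^{d-1}\cdot E$, and the integrand is at most $4\theta M$.

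For the lower bound, fix $F_1',\dots,F'_{i-1}$. The $i$-th integral is a continuous function of $(t_{i\alpha})_\alpha\in[-2,2]^N$, because $F_i'$ never vanishes on a component of the domain. For nested primes, its mean over the conjugates is as close as we like to its mean for the product of the equilibrium measures of $[-2,2]$. For that measure, the mean of $\log|a+tb|$ is at least $\log|b|$. So at each point the mean of the integrand is at least $\max_\alpha\log(|s_\alpha|e^{-M\varphi})\geqslant-\theta M$. This proves (3).

Let $c=d=1$, and write $F'=g+t_\ell s_N$, where $g$ is fixed by the earlier choices. We may assume that $g$ and $s_N$ have no common zero on $Y$. Then $Z$ is the fibre of the finite map $-g/s_N$ over $t_\ell$. By (C), as $\ell\to\infty$ the heights of all closed points of $Z$ tend to one limit. Their weighted mean is given by (3).
\end{proof}

\section{Curves}\label{sec:curves}

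In this section we treat dimension one. The use of Abel's theorem to correct a divisor follows \cite{Rum}.

\begin{lemma}\label{lem:roots}
Let $C$ be a smooth projective real curve with $C(\CC)$ connected, and let $B$ be an ample line bundle on it. Let $\varphi$ be a psh weight on $B$ whose curvature is supported in an open set $U\subset C(\RR)$. Let $\theta>0$. For all large even $M$ there is a real section $s$ of $MB$ with $\|s\|_{M\varphi}\leqslant e^{\theta M}$, such that every real section within $e^{-\theta M}$ of $s$ has only simple zeros, all in $U$.
\end{lemma}

\begin{proof}
Cut $\mu=dd^c\varphi$ into pieces by a partition of unity. Each piece has a continuous potential, and we may convolve it in a real analytic coordinate. So, after changing $\varphi$ by at most $\theta/2$, we may assume that $\mu$ has a smooth positive density on a finite union $I\subset U$ of disjoint closed arcs. We may also assume that $U$ contains an open arc $I_0$ whose closure is disjoint from $I$. Fix $o\in I_0$.

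Let $J^0$ be the identity component of the real Jacobian, and let $g$ be the genus. The Abel map $I_0^g\to J^0$ based at $o$ is a submersion at general points. A non-empty open subset of the compact connected group $J^0$ has an iterated sumset equal to $J^0$. So there is an even $N_0$ such that every class in $J^0$ has the form $\sum_{i\leqslant N_0}(y_i-o)$, where the $y_i\in I_0$ form at least three blocks of $g$ points, with the Abel map submersive on each block. A small perturbation of two blocks can be compensated on a third, so we can make the $y_i$ distinct. The same then holds for nearby classes. By compactness, the $y_i$ can be kept uniformly separated.

Divide $I$ into $M\deg B-N_0$ intervals of mass $1/M+O(1/M^2)$, with an even number on each arc. Let $D_1$ be the sum of their midpoints. Modulo $J^0$, the class of $MB-D_1-N_0o$ is twice a real class of degree zero. The component group of the real Jacobian is killed by $2$, so this class lies in $J^0$. Hence $D=D_1+\sum y_i$ is the divisor of a real section $s$ of $MB$, for suitable $y_i$ as above.

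Let $g(x,y)$ be a Green function of $C(\CC)$, with singularity $\log|x-y|$. After scaling $s$,
\[\log\bigl(|s|e^{-M\varphi}\bigr)(x)=\sum_{y\in D}g(x,y)-M\int g(x,y)\,d\mu(y).\]
Compare the integral with its Riemann sum. The right side is at most $O(\log M)$ everywhere. It is at least $-O(\log M)$ at points whose distance from $D$ is at least a fixed multiple of $1/M$. So the points of $D$ lie in disjoint intervals of $U$, at whose ends $s$ has opposite signs and length at least $M^{-O(1)}$. A sufficiently close real section has a zero in each interval, and this accounts for all its zeros.
\end{proof}

\begin{corollary}\label{cor:curve}
Let $\cY$ be an arithmetic variety with $\dim Y=1$. Let $\ov B=(\mathcal B,\varphi)$ have small bases, with $\mathcal B$ ample, $\varphi$ psh, and $dd^c\varphi$ supported in an open set $U\subset Y(\RR)$. Fix finitely many nef bundles $\ov E$ with smooth weights, and $\eta>0$. Then infinitely many totally real points $x$ have all their conjugates in $U$ and satisfy $|h_{\ov E}(x)-\ov B\cdot\ov E/\deg B|<\eta$ for each $\ov E$.
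\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:roots} on each component of $Y(\CC)$, and then Proposition \ref{prop:box} with $c=d=1$. Each conjugate of the resulting point is a zero of a conjugate of $F'$, so it lies in $U$.
\end{proof}

\section{Necks}\label{sec:necks}

In this section and the next we prove the following statement, which is purely Archimedean. We write $\deg C=A\cdot C$.

\begin{proposition}\label{prop:local}
Let $n\geqslant2$, and assume that every component of $X(\CC)$ has a real point. Let $w$ be a smooth weight on an ample bundle $A$, and let $u$ be its envelope over $X(\RR)$. Assume that the contact set $\Sigma$ lies in an open set $U\subset X(\RR)$. Fix a K\"ahler form $\omega$ and $\theta>0$.

For arbitrarily large $M$ there are real sections $F_1,\dots,F_{n-1}$ of $MA$, with $\|F_i\|_{Mu}\leqslant e^{\theta M}$, such that every real tuple $F'$ within $e^{-\theta M}$ of $F$ has the following properties. It is transversal, with zero locus a curve $C$. The bundle $A|_C$ has a psh weight $\varphi'\geqslant u$ whose curvature is supported in $C(\RR)\cap U$, and
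\[\int_C(\varphi'-u)\,\omega\leqslant\theta\deg C.\]
\end{proposition}

We treat the components of $X(\CC)$ separately, with the same numerical parameters. So assume that $X(\CC)$ is connected, and write $X$ for it.

Choose a smooth curve through a point of $U$, cut out by $n-1$ real sections of a very ample multiple of $A$. By Lemma \ref{lem:roots} and Serre vanishing, for large even $j$ a real section of the $j$-th power of this bundle cuts the curve transversally, and only in points of $U$. Replace each of the first $n-1$ sections by a product of $j$ general real sections close to it. After replacing $A$ by a multiple, we may thus assume that $A$ is very ample and has real sections $H_1,\dots,H_n$ that meet transversally, and only in points of $U$.

Fix a real basis of $H^0(X,A)$. Let $\varphi_\FS$ be its Fubini--Study weight, and $\Sph$ its unit sphere of real sections. Scale the $H_j$ to lie in $\Sph$. Choose small closed balls $\Sph_j\subset\Sph$ around them, and a compact set $\Omega\subset U$. We require that the interior of $\Omega$ in $X(\RR)$ contain $\Sigma$ and all common zeros of all tuples in $\Sph_1\times\dots\times\Sph_n$.

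We use random sections with the following laws:
\begin{itemize}
\item $G$ is uniform on $\Sph$;
\item $G_j$ is uniform on $\Sph_j$, for $1\leqslant j\leqslant n$;
\item $P$ is uniform on the unit sphere of real sections of $mA$, for the $L^2$ product given by $u$.
\end{itemize}
We give sections of $A$ degree $1$, and sections of $mA$ degree $m$. For a random section $H$ put $\varphi_H=\EE\log|H|/\deg H$. For each of our laws, the probability that $H$ has length less than $t$ at a point is $O(t)$, uniformly in the point. So $\varphi_H$ is a continuous psh weight on $A$. By (E), $\varphi_P\to u$ uniformly as $m\to\infty$.

Write the homogeneous coordinates of $z\in X$ as $x+iy$, with $x,y$ real and orthogonal. The mean of $\log\bigl||x|\cos t+i|y|\sin t\bigr|$ over the circle is $\log\frac{|x|+|y|}2$. Hence
\[\varphi_G=\varphi_\FS+\delta+\mathrm{const},\qquad\delta=\frac12\log\Bigl(1+\frac{2|x||y|}{|x|^2+|y|^2}\Bigr).\]
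The function $\delta$ is comparable to the distance to $X(\RR)$.

\begin{lemma}\label{lem:rho}
There is $\Lambda>1$ such that $dd^cw\leqslant\Lambda\,dd^c\varphi_\FS$, and such that the continuous function $\rho=w+\Lambda\delta-u$ is non-negative and vanishes exactly on $\Sigma$.
\end{lemma}

\begin{proof}
It suffices to show that $u-w=O(\delta)$ from above, near $X(\RR)$. Work in real coordinates, and consider a complex line $\zeta\mapsto x_0+\zeta e$ with $x_0,e$ real and $|e|=1$. Subtract from $u$ the affine part of $w$ at $x_0$. The result is subharmonic on a half disc of fixed radius. It is bounded above there, and it is at most $O(\zeta^2)$ on the diameter. By the Poisson formula it is at most $O(y)$ at $\zeta=iy$.
\end{proof}

\begin{construction}
Fix small positive numbers $\eps,b,\sigma$. Choose $m$ with $|\varphi_P-u|\leqslant b$, and a smooth weight $\varphi$ with $|\varphi-u|\leqslant b$ and $T=dd^c\varphi>0$. Let $k$ be large, and put $l=\lfloor\eps km\rfloor$ and $M=km+(n+1)l$. From now on $o(\cdot)$ refers to $k\to\infty$, with everything else fixed.

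There are $n-1$ \emph{slots}, one for each equation. In each slot choose $n+2$ \emph{classes} of independent random \emph{factors}: a class of $k$ factors of law $P$, and a class of $l$ factors for each of the laws $G,G_1,\dots,G_n$. For a class $S$, let $|S|$ be the total degree of its factors, and $\varphi_S$ the weight of their law. Let $F_i^0$ be the product of all factors in slot $i$. Let $R_i$ be an independent copy of $F_i^0$, and put
\[F_i=F_i^0+e^{-\sigma M}R_i,\qquad\varphi_*=\frac1M\sum_{S\text{ in slot }i}|S|\varphi_S.\]
The weight $\varphi_*$ does not depend on $i$, and $|\varphi_*-u|\leqslant b+O(\eps)$.
\end{construction}

In the next two lemmas, lengths and covariant derivatives of factors are taken with respect to $\varphi_\FS$. The factors of the $R_i$ are included.

\begin{lemma}\label{lem:general}
There is $c$ such that, for every fixed $c'>0$, the following hold with probability tending to $1$.
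\begin{enumerate}
\item For any $j\leqslant n+1$ distinct factors $Q_1,\dots,Q_j$ we have, everywhere on $X$,
\[|Q_1|+\dots+|Q_j|+|dQ_1\wedge\dots\wedge dQ_j|\geqslant k^{-c}.\]
\item For each class $S$ we have, uniformly on $X$,
\[\frac1{|S|}\sum_{Q\in S}\log\max\bigl(|Q|,k^{-c'}\bigr)=\varphi_S-\varphi_\FS+o(1).\]
\end{enumerate}
\end{lemma}

\begin{proof}
The minimum over $X$ of the left side of (1) is a continuous semialgebraic function of the tuple. By Bertini's theorem it vanishes on a set of measure zero. By the {\L}ojasiewicz inequality, it is less than $t$ with probability $O(t^\kappa)$, for some $\kappa>0$. There are $O(k^{n+1})$ tuples, so (1) follows.

The summands in (2) are independent, bounded by $O(\log k)$, and Lipschitz with constant $O(k^{c'})$. Truncation changes their expectations by $O(k^{-c'})$. Apply Hoeffding's inequality on a net of polynomial size.
\end{proof}

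Fix factors with these properties. The zero locus of $F^0$ is a union of smooth connected real curves $\Gamma$, one for each choice of a factor in every slot. We call them \emph{components}. A \emph{node} is a point of a component at which one more factor of $F^0$ vanishes. It lies on exactly two components, which differ in one slot.

\begin{lemma}\label{lem:necks}
There is $c_1$ such that the following hold for large $k$, with $r=k^{-c_1}$.
\begin{enumerate}
\item At each node, each of the two components has a holomorphic coordinate $x$ on a disc $|x|\leqslant2r$. On this disc $T$ is within a factor $2$ of the Euclidean area form, and $x$ is real if the node is real. The discs on a component are disjoint. Let $\Gamma^\circ$ be $\Gamma$ with the discs $|x|<r$ removed. On $\Gamma^\circ$, each factor of $F^0$ that does not define $\Gamma$ has length at least $k^{-O(1)}$.
\item Let $F'$ be a real tuple with $|F_i'-F_i|\leqslant e^{M(\varphi_*-2\sigma)}$. Then $F'$ is transversal. Its zero locus $C$ is glued from images of embeddings $\iota:\Gamma^\circ\to C$ and from one \emph{neck} for each node. The maps $\iota$ commute with conjugation and are exponentially $C^1$-close to the inclusions. Each neck has the form
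\[\{xy=t,\ |x|\leqslant r,\ |y|\leqslant r\},\qquad\log(1/|t|)\leqslant2\sigma M.\]
Its boundary circles are parametrised by $\iota$, and on it $T=O(|dx|^2+|dy|^2)$, with an absolute constant.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:general}(1), at any point at most $n$ factors have length less than $k^{-c-1}$. Call them \emph{short} at that point. They are part of a system of coordinates near the point, with radius and distortion polynomial in $k$. This gives (1) for large $c_1$: the coordinate $x$ is a multiple of the additional vanishing factor.

By Lemma \ref{lem:general}(2), on such a coordinate ball $F_i^0$ is the product of its short factors and a unit $V_i$, with $|V_i|=e^{M\varphi_*+o(M)}$. The same holds for $R_i$. Write $F_i'=F_i^0+W_i$. Then
\[|W_i|\leqslant e^{M\varphi_*-\sigma M+o(M)}.\]
At a node, $n$ factors of $F^0$ vanish, so no factor of $R_i$ is short and equality holds. By Cauchy's estimates, $W_i/V_i$ and its derivatives of any fixed order are at most $e^{-\sigma M+o(M)}$ on a smaller ball.

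So at a zero of $F'$ each slot has an exponentially short factor, and the zero is exponentially close to a component. Away from the nodes the equations have the form $z_i=g_i$, where the $z_i$ are coordinates and the $g_i$ are exponentially small. There $C$ is a graph over the component.

At a node, $n-2$ of the equations have this form. They cut out a surface with coordinates $x,y$, on which the last equation reads $xy=g(x,y)$. Here $g$ and its derivatives are at most $e^{-\sigma M+o(M)}$, and $|g(0,0)|=e^{-\sigma M+o(M)}$. The function $xy-g$ has one critical point, with critical value $-g(0,0)+O(e^{-2\sigma M+o(M)})$. By the Morse lemma, an exponentially small change of coordinates turns the equation into $xy=t$. Define $\iota$ on $r\leqslant|x|\leqslant2r$ by $x\mapsto(x,t/x)$, and similarly for $y$. Extend it over $\Gamma^\circ$ using the graphs and a partition of unity. All choices can be made compatible with conjugation.
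\end{proof}

\section{Energy}\label{sec:energy}

In this section we prove a Poincar\'e inequality on the curves $C$ of Lemma \ref{lem:necks}, and deduce Proposition \ref{prop:local}. We write $\cD(f)=\int df\wedge d^cf$ for the Dirichlet integral.

The first lemma compares measures on a single curve. Its last part is a form of the comparison principle of \cite{BT}.

\begin{lemma}\label{lem:compare}
Let $\Gamma\subset X$ be a smooth curve, and let $f\geqslant0$ be continuous on $\Gamma$ with $\cD(f)<\infty$. Let $\alpha,\gamma$ be psh weights on $A|_\Gamma$.
\begin{enumerate}
\item If $|\alpha-\gamma|\leqslant\beta$, then $\int f\,dd^c\alpha\leqslant\int f\,dd^c\gamma+\sqrt{2\beta\deg\Gamma\cdot\cD(f)}$.
\item If $|\alpha-\gamma|\leqslant\beta$, then $\int f^2\,dd^c\alpha\leqslant e^2\bigl(\int f^2\,dd^c\gamma+\beta\,\cD(f)\bigr)$.
\item If $|\alpha-u|\leqslant a/4$ and $|\gamma-\varphi_G|\leqslant a/4\Lambda$, then
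\[\int_{\rho<a}f\,dd^c\alpha\leqslant\Lambda\int_{\rho\leqslant3a}f\,dd^c\gamma+\sqrt{3a\Lambda\deg\Gamma\cdot\cD(f)}.\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $h=\alpha-\gamma$. Then $\cD(h)=-\int h\,dd^ch\leqslant2\beta\deg\Gamma$, and (1) follows from the Cauchy--Schwarz inequality. For (2), integrate $f^2dd^c(e^{h/\beta})$ by parts and complete the square. This gives $\int f^2e^{h/\beta}dd^ch\leqslant\beta\int e^{h/\beta}df\wedge d^cf$.

For (3), put $v=w+\Lambda(\delta+\gamma-\varphi_G)$ and $h=(\alpha-v+2a)^+$. We have $|\alpha-v+\rho|\leqslant a/2$. So $0\leqslant h\leqslant3a$, the function $h$ is positive where $\rho<a$, and it vanishes where $\rho>5a/2$. Moreover
\[h+\Lambda\gamma=\max\bigl(\alpha+(\Lambda\varphi_\FS-w)+\mathrm{const},\ \Lambda\gamma\bigr)\]
is psh by Lemma \ref{lem:rho}, and its curvature is at least $dd^c\alpha$ where $h>0$. Hence
\[dd^ch\geqslant1_{\rho<a}\,dd^c\alpha-\Lambda\,1_{\rho\leqslant3a}\,dd^c\gamma.\]
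In particular $\cD(h)=-\int h\,dd^ch\leqslant3a\Lambda\deg\Gamma$. Integrate the displayed inequality against $f$, and use the Cauchy--Schwarz inequality.
\end{proof}

Below, constants in $O(\cdot)$ depend only on the data fixed before the construction. Constants in $O_\eps(\cdot)$ may also depend on $\eps$. Neither kind depends on $b,m,\sigma,k$, or on the parameter $a$ chosen in the proof.

\begin{proposition}\label{prop:poincare}
Let $\eps$ be small. One can choose $b,\sigma\leqslant\eps$ and $m$, and then the factors for every large $k$, so that the following holds for all $C$ as in Lemma \ref{lem:necks}. If $\psi\geqslant0$ is continuous on $C$ and vanishes on $C(\RR)\cap\Omega$, then
\[\int_C\psi\,T\leqslant O(1)\sqrt{\eps\deg C\cdot\cD(\psi)}.\]
\end{proposition}

\begin{proof}
We may assume that $\cD(\psi)=\deg C=M^{n-1}A^n$. On each component $\Gamma$, extend $\psi\circ\iota$ harmonically across the removed discs, to a function $\psi_\Gamma\geqslant0$. The energy of the extension on a disc is bounded by a constant times the energy on the annulus $r\leqslant|x|\leqslant2r$. So $\sum_\Gamma\cD(\psi_\Gamma)=O(\deg C)$.

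A \emph{type} $\bS=(S_1,\dots,S_{n-1})$ is a choice of a class in each slot. The components of type $\bS$ have total degree $\deg\bS=|S_1|\cdots|S_{n-1}|A^n$. Let $j(\bS)$ be the number of these classes whose law is not $P$. Then $\deg\bS/\deg C$ is comparable to $\eps^{j(\bS)}$, so
\begin{equation}\label{eq:typeenergy}
\sum_{\Gamma\text{ of type }\bS}\cD(\psi_\Gamma)=O(\eps^{-j(\bS)})\deg\bS.
\end{equation}

\emph{Step 1: measures.} We use probability measures on the disjoint union of the components of type $\bS$, and we write $\psi$ for the functions $\psi_\Gamma$ together. The first measure is $T_\bS=T/\deg\bS$. Next, let $S$ be a class in any slot. Consider the nodes cut on the components of type $\bS$ by the factors in $S$. Let $\nu_{\bS,S}$ be the mean, over these nodes, of the uniform measures on the circles $|x|=r$.

On a component $\Gamma$, add up $\log|Q|$ over the factors $Q\in S$ that do not define $\Gamma$, and divide by their total degree. In the disc around each zero, replace $\log|x|$ by $\log\max(|x|,r)$. This gives a psh weight on $A|_\Gamma$ with curvature $\deg\bS\cdot\nu_{\bS,S}$. By Lemmas \ref{lem:general}(2) and \ref{lem:necks}(1), it equals $\varphi_S+o(1)$, uniformly in $\Gamma$. So Lemma \ref{lem:compare} applies to all these measures, and all the weights involved are within $O(1)$ of each other.

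\emph{Step 2: crossing the necks.} At a node $p$ on $\Gamma$, the value $\psi_\Gamma(p)$ is the mean of $\psi_\Gamma$ on the circle. Let $\cD_p$ be the energy of $\psi$ on the neck and on the two adjacent annuli. Then $\sum_p\cD_p\leqslant\deg C$.

Suppose that $\bS$ and $\bS'$ differ only in slot $i$. Then $\nu_{\bS,S_i'}$ and $\nu_{\bS',S_i}$ are indexed by the same nodes, and give them the same masses. The number of these nodes is at least a constant times $\eps^nM\deg C$. So the mean of $\cD_p$ over them is $O_\eps(1/M)$. The neck has modulus $O(\sigma M)$, so
\[|\psi_\Gamma(p)-\psi_{\Gamma'}(p)|^2=O(\sigma M)\,\cD_p\]
for the two components through $p$. Hence
\begin{equation}\label{eq:cross}
\text{the mean of }|\psi_\Gamma(p)-\psi_{\Gamma'}(p)|^2\text{ over these nodes is }O_\eps(\sigma).
\end{equation}

By the Poincar\'e inequality on an annulus, the mean of $\psi_\Gamma^2$ on the circle is at most $2\psi_\Gamma(p)^2+O(\cD_p)$. If $p$ is real and lies in a fixed compact subset of the interior of $\Omega$, then $\psi_\Gamma$ vanishes on the real segments of the annulus. In that case the mean is $O(\cD_p)$. So such nodes contribute $o(1)$ to the integrals of $\psi$ and $\psi^2$ against any $\nu_{\bS,S}$.

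\emph{Step 3: a bound in $L^2$.} We claim that
\begin{equation}\label{eq:L2}
\int\psi^2\,d\nu=O_\eps(1)\quad\text{for all the measures }\nu\text{ of Step 1.}
\end{equation}
Take the type with laws $(G_1,\dots,G_{n-1})$, and a class $S$ of law $G_n$. All the nodes of $\nu_{\bS,S}$ are real and lie in a fixed compact subset of the interior of $\Omega$. So \eqref{eq:L2} holds for this measure. By Lemma \ref{lem:compare}(2) and \eqref{eq:typeenergy}, it passes from one measure to any other measure on the same type. By Step 2, it passes from $\nu_{\bS,S_i'}$ to $\nu_{\bS',S_i}$. Changing one slot at a time, we reach every type.

\emph{Step 4: the main type.} Let $\mathbf P$ and $\mathbf G$ be the types with laws $(P,\dots,P)$ and $(G,\dots,G)$. Let $a>0$ be small, and assume that $b\leqslant a/8$.

Apply Lemma \ref{lem:compare}(3) on the components of type $\mathbf P$, to pass from $T_{\mathbf P}$ to the nodes cut by the class $G$ of slot $1$. Cross these nodes using \eqref{eq:cross}. We are now on the type $(G,P,\dots,P)$, with the measure given by the class $P$ of slot $1$. Its weight is within $a/4$ of $u$. So we can apply Lemma \ref{lem:compare}(3) again, with $4a$ in place of $a$ and the class $G$ of slot $2$, and cross again. Here we use that $\rho$ varies by $o(1)$ near a node. After $n-1$ crossings we are on the type $\mathbf G$. One more application, with a class $S$ of law $G$, gives
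\[\int_{\rho<a}\psi\,dT_{\mathbf P}\leqslant\Lambda^n\int_{\rho<4^na}\psi\,d\nu_{\mathbf G,S}+O_\eps(\sqrt a+\sqrt\sigma).\]

For small $a$, the real points with $\rho\leqslant2\cdot4^na$ lie in the interior of $\Omega$. So the real nodes contribute $o(1)$ on the right. Let $\beta_1$ be the proportion of the nodes of $\nu_{\mathbf G,S}$ that are not real and have $\rho<2\cdot4^na$. Let $\beta_2=T_{\mathbf P}\{\rho\geqslant a\}$. By \eqref{eq:L2} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:maintype}
\int\psi\,dT_{\mathbf P}\leqslant O_\eps\bigl(\sqrt a+\sqrt\sigma+\sqrt{\beta_1}+\sqrt{\beta_2}\bigr)+o(1).
\end{equation}

The numbers $\beta_1,\beta_2$ depend only on the factors, and not on $C$ or $\psi$. The expectation of $\beta_1$ is the expected proportion of such points in the intersection of $n$ independent sections of law $G$. It does not depend on $m$ or $k$. It tends to $0$ with $a$, because $\rho>0$ outside $X(\RR)$. By the Poincar\'e--Lelong formula and Fubini's theorem,
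\[\EE\beta_2=\frac1{A^n}\int_{\rho\geqslant a}dd^c\varphi\wedge(dd^c\varphi_P)^{n-1}.\]
For fixed $a$ this tends to $0$ with $b$. Indeed, the measure tends to $(dd^cu)^n$ by (E), and that measure is carried by $\Sigma$.

Given $\eps$, choose $a$, then $b$ and $m$, and then $\sigma$. By Markov's inequality, for large $k$ we can choose factors that satisfy Lemma \ref{lem:general} and have $\beta_1,\beta_2$ at most ten times their expectations. In this way we make the right side of \eqref{eq:maintype} less than $\eps$.

\emph{Step 5: the other types.} Let $\bS'$ be obtained from $\bS$ by replacing the class of law $P$ in one slot by another class. Apply Lemma \ref{lem:compare}(1) on both types, and \eqref{eq:cross} between them. By \eqref{eq:typeenergy},
\[\int\psi\,dT_{\bS'}\leqslant\int\psi\,dT_\bS+O(\eps^{-j(\bS')/2})+O_\eps(\sqrt\sigma).\]
For small $\sigma$, induction gives $\int\psi\,dT_\bS=O(\eps^{-j(\bS)/2})$. Since $\deg\bS=O(\eps^{j(\bS)})\deg C$, we get
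\[\sum_\Gamma\int_\Gamma\psi_\Gamma\,T=O(\sqrt\eps)\deg C.\]

\emph{Step 6: back to $C$.} The integral of $\psi T$ over $\iota(\Gamma^\circ)$ is at most $2\int_\Gamma\psi_\Gamma T$. Consider the half $|y|\leqslant|x|$ of the neck at $p$, which is attached to a component $\Gamma$. There $T=O(|dx|^2)$. The mean of $\psi$ on the circle $|x|=s$ is at most $\psi_\Gamma(p)+O(\sqrt{\cD_p\log(r/s)})$. So the integral of $\psi T$ over this half is $O(r^2\psi_\Gamma(p)+r^2\sqrt{\cD_p})$.

As $\psi_\Gamma$ is harmonic on the disc $|x|<r$, the first term is bounded by a constant times the integral of $\psi_\Gamma T$ over that disc. There are $O(M^n)$ nodes, so the second terms add up to $o(\deg C)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Take $\eps$ small, and the sections $F_i$ given by Proposition \ref{prop:poincare}. We have $|\varphi_*-u|+2\sigma=O(\eps)$. So $\|F_i\|_{Mu}\leqslant e^{\theta M}$ by Lemma \ref{lem:general}(2), and every real $F'$ within $e^{-\theta M}$ of $F$ satisfies the hypothesis of Lemma \ref{lem:necks}(2).

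Choose a finite union of closed arcs in $C(\RR)\cap U$ that contains $C(\RR)\cap\Omega$. It is non-empty, because there are real nodes in the interior of $\Omega$. Let $\varphi+\psi$ be the envelope of $\varphi|_C$ over it. Then $\psi\geqslant0$, and $\psi$ vanishes on the arcs, which carry $dd^c(\varphi+\psi)$. Hence
\[\cD(\psi)=-\int\psi\,dd^c\psi=\int\psi\,T.\]
By Proposition \ref{prop:poincare}, this number is $O(\eps)\deg C$. By Lemma \ref{lem:compare}(1), $\int_C\psi\,dd^c\varphi_\FS=O(\sqrt\eps)\deg C$. So $\varphi'=\varphi+\psi+b$ has the required properties when $\eps$ is small.
\end{proof}

\section{Existential closedness}

In this section we prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The case $n=0$ is clear. Every hermitian line bundle is a uniform limit of differences of nef $\QQ$-bundles with smooth weights. There are countably many models and line bundles, and the spaces of weights are separable. So, after passing to a model, it suffices to treat finitely many such nef bundles $\ov E$ on $\cX$. Given $\eta>0$ and a proper closed subset $Y_0\subset X$, we must find a totally real point $x\notin Y_0$, with conjugates in $U$, such that $|h_{\ov E}(x)-\tau(\ov E)|<3\eta$ for each $\ov E$.

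Replace $\cX$ by the model of Proposition \ref{prop:pol}, and let $\ov A=(\cA,u)$ be as there. If $n=1$, apply Corollary \ref{cor:curve}.

Let $n\geqslant2$. For small $\theta$, take $F$ from Proposition \ref{prop:local}, and apply Proposition \ref{prop:box} with $c=n-1$. We obtain a smooth complete intersection curve $C\not\subset Y_0$ over a totally real number field, with
\[\ov A\cdot\ov E\cdot C/\deg C=\ov A^n\cdot\ov E/A^n+O(\theta).\]
Every complex fibre of $C$ is connected, and it is one of the curves in Proposition \ref{prop:local}. Let $\mathcal C$ be the closure of $C$. Let $\ov B$ be $\cA|_{\mathcal C}$, equipped on each complex fibre with the weight $\varphi'$. Since $\varphi'\geqslant u$, and restriction of sections is surjective in large degree, $\ov B$ has small bases. Moreover
\[\ov B\cdot\ov E=\ov A\cdot\ov E\cdot C+\int_{C(\CC)}(\varphi'-u)\,c_1(\ov E)=\ov A\cdot\ov E\cdot C+O(\theta)\deg C.\]
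The constants do not depend on $\theta$. So $\ov B\cdot\ov E/\deg B$ is within $2\eta$ of $\tau(\ov E)$ when $\theta$ is small. The curvature of $\ov B$ is supported on real points over $U$, and Corollary \ref{cor:curve} gives the point $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ec}]
Let $F$ be a totally real GVF extension of $\Qtr$. Let $a$ be a finite tuple from $F$, and let $K\subset\Qtr$ be a number field. Choose an arithmetic variety with function field $K(a)$, and let $x_j$ be given by Theorem \ref{thm:main}. After replacing $x_j$ by a conjugate, we may assume that it induces the identity on $K$.

Consider the tuples $a(x_j)$ in $\Qtr$. Each polynomial equation or inequation over $K$ satisfied by $a$ holds for $a(x_j)$ when $j$ is large. The height of any tuple of polynomials over $K$ evaluated at $a(x_j)$ converges to its height at $a$. This is existential closedness, in the sense of \cite[Definition 12.1]{BDHS}. The same argument with $K=\QQ$ applies to any totally real GVF, and the second assertion follows by compactness.
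\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:duality}]
Let $\lambda$ be the supremum in the statement. By the product formula, each section $s$ bounds from below the heights of the totally real points outside its divisor. So the infimum is at least $\lambda$.

Let $\lambda'>\lambda$ be rational. Consider the hermitian $\QQ$-line bundles on models. Let $\mathcal P$ be the convex cone of those for which some multiple has a non-zero integral section of length at most $1$ at all real points. Since $\cX$ is normal, and the real points of a model have dense image in $X(\RR)$, we have $\ov L-\lambda'\ov1\notin\mathcal P$. For large $c$ the class $\ov L+c\ov1$ is big, so it is an order unit for $\mathcal P$.

By the Hahn--Banach theorem there is a linear functional $\tau$, non-negative on $\mathcal P$, with
\[\tau(\ov L-\lambda'\ov1)\leqslant0<\tau(\ov L+c\ov1).\]
Then $\tau(\ov1)>0$, and we normalise it to be $1$. The cone $\mathcal P$ contains the effective classes, and all weights on the trivial bundle that vanish on the real points. So $\tau$ is a totally real GVF structure with $\tau(\ov L)\leqslant\lambda'$. Now apply Theorem \ref{thm:main}.
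\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:serre}]
Assume (2). By the product formula, the mean of $\log|f|$ over the conjugates of $x_j$ is at least $-\deg f\cdot\mathrm{den}(x_j)$ for large $j$. Since $\log|f|$ is upper semicontinuous, (1) follows.

Assume (1). Each $\log|f|$ is integrable, so $\mu$-almost every point defines an embedding of $\QQ(z_1,\dots,z_n)$ into $\RR$. Give these places the measure $\mu$. Give the $p$-adic Gauss valuation the mass $\log p$. For each irreducible non-constant $f\in\ZZ[z_1,\dots,z_n]$, up to sign, give the valuation $\mathrm{ord}_f$ the mass $\int\log|f|\,d\mu\geqslant0$. The product formula holds for every irreducible element of $\ZZ[z_1,\dots,z_n]$, so it holds for all rational functions.

This is a totally real GVF structure $\tau$ with $\mu_\tau=\mu$, in which
\[h(1:z_1:\dots:z_n)=\int\log\max(1,|z_1|,\dots,|z_n|)\,d\mu.\]
Apply Theorem \ref{thm:main} on $\PP^n_\ZZ$. The Galois orbits of the $x_j$ lie in $U$ and converge to $\mu$. Both $h(1:x_j)$ and its Archimedean part converge to the integral above, so $\mathrm{den}(x_j)\to0$.
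\end{proof}

\end{document}
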